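\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\ii}{\mathrm i}
\newcommand{\cb}{\mathrm{cb}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Spherical partial sums]{Spherical Partial Sums of Fourier Series on Non-amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated group, and let $S_N$ be the operator that keeps the terms of word length at most $N$ in a Fourier series on the group von Neumann algebra $\LL(G)$. We prove that if $G$ is a non-abelian free group, or any non-elementary hyperbolic group, then the operators $S_N$ are uniformly bounded on $L^p(\LL(G))$ only for $p=2$. For free groups, unboundedness was known for $p<3/2$ and $p>3$. We also prove that for every non-amenable group, every word length and every $p\ne2$, the operators $S_N$ are not uniformly completely bounded on $L^p(\LL(G))$.
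\end{abstract}

\maketitle

\section{Introduction}

The first use of M.~Riesz's theorem on conjugate functions was to show that the Fourier series of a function in $L^p(\mathbb T)$, $1<p<\infty$, converges in norm. Randrianantoanina \cite{R} extended the theorem on conjugate functions to the finite maximal subdiagonal algebras of Arveson \cite{A}, and the cotype problem that ends his paper has recently been solved in \cite{GHXZ}. The question of mean convergence has a non-commutative form as well. If a group $G$ has a left-invariant order, its positive cone spans a subdiagonal algebra of the group von Neumann algebra $\LL(G)$, and \cite{R} shows that the Fourier projections onto order intervals are uniformly bounded on $L^p(\LL(G))$. But $\Z$ is the only non-trivial ordered group whose intervals are all finite. On a finitely generated group the natural partial sums are instead the sums $S_N$ over the balls of a word metric.

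On $\Z^k$ with its usual generators the $S_N$ are uniformly bounded for $1<p<\infty$, because the balls are intersections of a fixed number of half-spaces. For Euclidean balls in dimension at least two, Fefferman \cite{F} showed that boundedness fails whenever $p\neq2$. The case of free groups was studied by Bo\.zejko and Fendler \cite{BF}. Using radial functions, they proved that the $S_N$ are unbounded for $p<3/2$ and $p>3$. They also proved that radial expansions do converge for $3/2<p<3$. Since then many bounded idempotent multipliers have been found on free groups and related groups \cite{MR,GPX,LX}, and Fefferman's theorem has been extended to Schur multipliers and Lie groups \cite{PST}. As far as we know, the behaviour of $S_N$ on free groups for $3/2<p<3$ has remained open.

We settle this question, and show that the obstruction is present in every non-amenable group. If $G$ is a non-elementary hyperbolic group, or contains $\F_2\times\F_2$, then for every word length and every $p\ne2$ there is an element of $L^p(\LL(G))$ whose spherical partial sums are unbounded (Theorem~\ref{scalar}). Consequently, on a hyperbolic group the analogue of Riesz's convergence theorem holds if and only if the group is virtually cyclic. For an arbitrary non-amenable group we prove that the $S_N$ are not uniformly bounded when matrix coefficients are allowed (Theorem~\ref{matrix}). We have not been able to remove the matrices in that generality.

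Both results are deduced from one example (Theorem~\ref{model}), which plays the part of the Besicovitch set. It is a long product of free matrices, each close to a unitary. When its Fourier coefficients are multiplied by $e^{\ii t|g|}$, the product stays bounded in $L^4$ for small $t$, while its square function over spheres concentrates on a projection of small trace. The passage from partial sums to square functions follows the lemma of Y.~Meyer used in \cite{F}. The moment computations are of the kind familiar in free probability \cite{VDN}, and the transfer to other groups uses Fell's absorption principle and the speed of random walks.

Background on non-commutative $L^p$-spaces can be found in \cite{PX2}, on hyperbolic groups in \cite{GH}, and on random walks in \cite{W}.

\section{Definitions and preliminary results}

For a discrete group $G$ we identify $g\in G$ with the unitary $\lambda(g)\in\LL(G)$. We write $M_d[G]$ for the $*$-algebra of finite sums $x=\sum_g\hat x(g)g$ with coefficients $\hat x(g)\in M_d$. We put $E(x)=\hat x(e)$ and $\tau=\tr\circ E$, where $\tr$ is the normalized trace of $M_d$. All $L^p$-norms are taken with respect to normalized traces. Integrals in the variables $t,t',t'',\theta$ are over $[-\pi,\pi]$ with normalized Lebesgue measure. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ denote inequalities up to absolute constants.

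\begin{definition}
Let $|\cdot|$ be the word length of $G$ for a finite symmetric generating set. The \emph{spherical partial sums} are
$$S_Nx=\sum_{|g|\le N}\hat x(g)g .$$
We denote by $\|S_N\|_p$ the norm of $S_N$ on $L^p(\LL(G))$, and by $\|S_N\|_{p,\cb}$ the supremum over $d$ of its norms on $L^p(M_d\otimes\LL(G))$.
\end{definition}

The operator $S_N$ is an orthogonal projection on $L^2$. By duality, each of these norms takes the same value at $p$ and at the conjugate exponent. By interpolation, uniform boundedness for one $p>2$ implies uniform boundedness for all exponents between $2$ and $p$. So, to prove unboundedness for all $p\ne2$, it is enough to consider $2<p\le4$.

\begin{definition}
A \emph{weighted free group} is the free group $\F$ on a finite set of letters, each letter $a$ having a weight $\ell(a)>0$. The weight $\ell(g)$ of $g\in\F$ is the sum of the weights of the letters in its reduced word, where $a^{-1}$ has the same weight as $a$. A reduced word is \emph{simple} if no letter occurs in it twice, with either sign. For $x\in M_d[\F]$ we put
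$$T_\rho x=\sum_{\ell(g)\le\rho}\hat x(g)g .$$
\end{definition}

We need three elementary facts.

\begin{lemma}\label{free}
Let $\F=\F'*\F''$ and $1\le k\le3$. If $z_1,\dots,z_k\in M_d[\F']$, $\delta_1,\dots,\delta_k\in M_d[\F'']$ and $E(\delta_i)=0$ for all $i$, then
$$\tau(z_1\delta_1\cdots z_k\delta_k)=\tau\big(E(z_1)\delta_1\cdots E(z_k)\delta_k\big).$$
Moreover, $\tau(zz')=\tr(E(z)E(z'))$ for all $z\in M_d[\F']$ and $z'\in M_d[\F'']$.
\end{lemma}

\begin{proof}
The last assertion holds because $\F'\cap\F''=\{e\}$. For the first, suppose that $g_1h_1\cdots g_kh_k=e$ with $g_i\in\F'$ and $h_i\in\F''\setminus\{e\}$. We must show that every $g_i$ is trivial. Since $g_1\cdots g_k=e$, the number of non-trivial $g_i$ is not one. It is not $k$ either, because the word would then be reduced. The remaining case is $k=3$ with exactly one trivial $g_i$, and after a cyclic permutation we may suppose it is $g_3$. Then $g_1h_1g_2\in\F''$, which is impossible.
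\end{proof}

\begin{lemma}\label{twirl}
Let $R\in M_d$ be a unitary matrix whose entries have modulus $d^{-1/2}$. Let $a_1,\dots,a_d,a_1',\dots,a_d'$ be distinct letters, and put
$$w=\diag(a_i)\,R\,\diag(a_i').$$
Then $w$ is unitary, and $E(w^*zw)=\tau(z)I$ for every $z\in M_d[\F]$ that does not involve these letters.
\end{lemma}

\begin{proof}
The $(i,j)$ entry of $w^*zw$ is $\sum_{k,l}\overline{R_{ki}}R_{lj}\,(a_i')^{-1}a_k^{-1}z_{kl}\,a_la_j'$. A term can have non-zero trace only when $i=j$ and $k=l$, and its trace is then $d^{-1}\tau(z_{kk})$.
\end{proof}

\begin{lemma}\label{moments}
Let $z\in M_d[\F]$, $1\le p<\infty$ and $\varepsilon>0$. There are a finite set $\Sigma\subset M_d[\F]$ and $\varepsilon'>0$ with the following property. If $\Pi$ is a unital $*$-homomorphism from $M_d[\F]$ to a von Neumann algebra with a normalized trace $\tau$, and $|\tau(\Pi y)-\tau(y)|\le\varepsilon'$ for all $y\in\Sigma$, then
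$$\big|\,\|\Pi z\|_p-\|z\|_p\big|\le\varepsilon .$$
\end{lemma}

\begin{proof}
The operator norms of $z$ and $\Pi z$ are at most $C=\sum_g\|\hat z(g)\|$. Approximate $s^{p/2}$ uniformly on $[0,C^2]$ by a polynomial, and let $\Sigma$ consist of the value of that polynomial at $z^*z$.
\end{proof}

\section{Truncations and spherical partial sums}

We start with the example from which everything else will follow.

\begin{theorem}\label{model}
For every sufficiently large integer $n$ there exist a weighted free group $\F$, an integer $d$, a number $\rho\in\mathbb N+\frac12$ with $\rho\lesssim n^5$, and an element $f\in M_d[\F]$ supported on simple words of integer weight, such that
$$\|f\|_4\lesssim1\qquad\text{and}\qquad
\|T_\rho f\|_p\gtrsim(\log n)^{\frac12(\frac12-\frac1p)}\quad\text{for } 2<p\le4 .$$
\end{theorem}

Three lemmas prepare the proof. The first is the standard realization of a Blaschke factor by a product of plane rotations.

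\begin{lemma}\label{blaschke}
Let $n\ge1$ and $0<\eta<1$. There is a unitary matrix $U$, indexed by $\{-n,\dots,n\}\cup\{\infty\}$, such that $U_{ij}=0$ for $-n\le j<i\le n$ and
$$\|\xi-U\xi\|^2=\int K_\eta(\theta)\Big|\sum_{|j|\le n}\xi_je^{\ii j\theta}\Big|^2d\theta\qquad\text{whenever }\xi_\infty=0 .$$
Here $K_\eta\ge0$, $\int K_\eta=2\eta$, and $K_\eta(\theta)\le8\eta^2$ for $\pi/4\le|\theta|\le\pi$.
\end{lemma}

\begin{proof}
Put $\alpha=1-\eta$ and $\alpha'=(1-\alpha^2)^{1/2}$. Let $R_j$ be the rotation given by
$$R_je_j=\alpha e_j+\alpha'e_\infty,\qquad R_je_\infty=-\alpha'e_j+\alpha e_\infty,$$
which fixes the other basis vectors. Put $U=R_{-n}R_{-n+1}\cdots R_n$. For finite indices $i,j$ we have $U_{ij}=0$ if $i>j$, $U_{jj}=\alpha$, and $U_{ij}=-(1-\alpha^2)\alpha^{j-i-1}$ if $i<j$. Thus $U_{ij}$ is the Taylor coefficient of order $j-i$ of
$$\Theta(z)=\frac{\alpha-z}{1-\alpha z}.$$
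Since $\|\xi-U\xi\|^2=2\|\xi\|^2-2\operatorname{Re}\langle U\xi,\xi\rangle$, the formula holds with
$$K_\eta(\theta)=2-2\operatorname{Re}\Theta(e^{\ii\theta})=|1-\Theta(e^{\ii\theta})|^2
=\frac{\eta^2|1+e^{\ii\theta}|^2}{|1-\alpha e^{\ii\theta}|^2}.$$
The integral of $K_\eta$ is $2-2\alpha=2\eta$. The denominator is at least $1/2$ when $\pi/4\le|\theta|\le\pi$.
\end{proof}

From now on $n\ge3$, and we put
$$d=2n+3,\qquad \kappa=\frac1{n^2d}.$$
The next lemma provides the factors of our product. Their defect of unitarity has square of order $\kappa\eta$ on average, but only of order $\kappa\eta^2$ for small $t$.

\begin{lemma}\label{factor}
There is an even trigonometric polynomial $\phi$ with non-negative coefficients such that
\begin{equation}\label{phi}
e^{-\kappa t^2/2}\le\phi(t)\le e^{-\kappa t^2/40}\qquad(|t|\le\pi)
\end{equation}
and the following holds. For each $\eta\in[1/n,1)$ there are a weighted free group $\F$ and an element $u\in M_d[\F]$, supported on simple words with weights in $n+3+\{-n,\dots,n\}$, for which
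$$u(t)=\sum_ge^{\ii t(\ell(g)-n-3)}\hat u(g)g\qquad\text{and}\qquad\delta(t)=u(t)u(t)^*-I$$
satisfy:
\begin{itemize}
\item[(1)] $\tau(u(t)u(t')^*)=\phi(t-t')$ and $E(\delta(t))=0$;
\item[(2)] $\|\delta(t)\|_\infty\lesssim1$ and $\|\delta(t)\|_2^2\lesssim\kappa\eta$ for all $t$;
\item[(3)] $\|\delta(t)\|_2^2\lesssim\kappa\eta^2$ for $|t|\le\pi/4$;
\item[(4)] $\|\int\delta(t)\,dt\|_2^2\gtrsim\kappa\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The matrix.} Let $\psi(\theta)=\max\{-\cos\theta,0\}$. Its non-zero Fourier coefficients are
$$\beta_0=\frac1\pi,\qquad\beta_{\pm1}=-\frac14,\qquad\beta_{\pm2k}=\frac{(-1)^{k+1}}{\pi(4k^2-1)}\quad(k\ge1).$$
We have $\sum\beta_j^2=\sum j^2\beta_j^2=1/4$. The partial sum $\psi_n(\theta)=\sum_{|j|\le n}\beta_je^{\ii j\theta}$ satisfies $\|\psi-\psi_n\|_\infty\le1/n$.

Let $\beta(t)$ be the column vector with entries $\beta_je^{\ii jt}$ for $|j|\le n$, and with entry $0$ at the index $\infty$. Take $U$ from Lemma~\ref{blaschke}, add one more index $*$, and define $d\times d$ matrices
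$$W(t)=\begin{pmatrix}U&n^{-1}\beta(t)\\-n^{-1}\beta(t)^*&1\end{pmatrix},\qquad V(t)=\nu\,W(t).$$
Here $\nu=\diag(\nu_i)$ is the positive diagonal matrix that gives every row of $V(t)$ norm one. It depends neither on $t$ nor on $\eta$, and it satisfies $1/2\le\nu_i^2\le1$ and $\nu_{-j}=\nu_j$.

\smallskip
\emph{The words.} Give row $i$ a position $P(i)$ and column $j$ a position $Q(j)$ as follows:
\begin{gather*}
P(j)=Q(j)=j\quad(|j|\le n),\\
P(\infty)=Q(*)=-n-1,\qquad P(*)=Q(\infty)=n+1 .
\end{gather*}
Take letters $s_{-n},\dots,s_{n+1}$ of weight $1/2$. Put $\gamma_{-n-1}=e$ and $\gamma_j=s_{-n}\cdots s_j$. Then $\gamma_i^{-1}\gamma_j$ is a simple word of weight $|i-j|/2$. Take further letters $b_i$ and $b_j'$, one for each row and each column, with $\ell(b_*)=\ell(b_*')=1$ and
$$\ell(b_i)=1+\frac{n+1+P(i)}2,\qquad\ell(b'_j)=1+\frac{n+1-Q(j)}2\qquad(i,j\ne*).$$
Define
$$B=\diag\big(b_i\gamma_{P(i)}^{-1}\big),\qquad B'=\diag\big(\gamma_{Q(j)}b_j'\big),\qquad u=BV(0)B'.$$
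The $(i,j)$ entry of $u$ is $V(0)_{ij}$ times the simple word $g_{ij}=b_i\gamma_{P(i)}^{-1}\gamma_{Q(j)}b_j'$. If $U_{ij}\ne0$, then $P(i)\le Q(j)$, and so $\ell(g_{ij})=n+3$. Also
$$\ell(g_{**})=n+3,\qquad\ell(g_{j*})=n+3+j,\qquad\ell(g_{*j})=n+3-j\qquad(|j|\le n).$$
Therefore $u(t)=BV(t)B'$.

\smallskip
\emph{Proof of} (1). We have $\tau(u(t)u(t')^*)=\tr(V(t)V(t')^*)=\phi(t-t')$, where
$$\phi(t)=\frac1d\sum_{i,j}|V(0)_{ij}|^2e^{\ii t(\ell(g_{ij})-n-3)}
=1-\kappa\sum_{|j|\le n}\beta_j^2(\nu_j^2+\nu_*^2)(1-\cos jt).$$
The first expression shows that the coefficients of $\phi$ are non-negative, and the second that $\phi$ is even and independent of $\eta$. The bound $\sum j^2\beta_j^2\le1/4$ gives $1-\phi(t)\le\kappa t^2/4\le1/2$. The terms $j=\pm1$ give $1-\phi(t)\ge\kappa t^2/40$. This proves \eqref{phi}.

Next, $\delta(t)=B\Delta(t)B^*$ with $\Delta(t)=V(t)V(t)^*-I$. The matrix $\Delta(t)$ has zero diagonal, and the diagonal entries of $B$ are distinct group elements. Hence $E(\delta(t))=0$.

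\smallskip
\emph{Proof of} (2), (3) \emph{and} (4). The matrix $\Delta(t)$ is obtained by deleting the diagonal of
$$W(t)W(t)^*=\begin{pmatrix}I+n^{-2}\beta(t)\beta(t)^*&n^{-1}(I-U)\beta(t)\\ n^{-1}\beta(t)^*(I-U)^*&1+n^{-2}\|\beta(t)\|^2\end{pmatrix}$$
and multiplying by $\nu$ on both sides. Since $1/n\le\eta$, its Hilbert--Schmidt norm satisfies
$$\|\Delta(t)\|_{HS}^2\le n^{-2}\big(\eta^2+2\|(I-U)\beta(t)\|^2\big).$$
By Lemma~\ref{blaschke},
$$\|(I-U)\beta(t)\|^2=\int K_\eta(\theta)|\psi_n(\theta+t)|^2d\theta .$$
This is at most $8\eta$ for every $t$. If $|t|\le\pi/4$, then $|\psi_n(\theta+t)|\le1/n$ for $|\theta|\le\pi/4$, because $\psi$ vanishes on $[-\pi/2,\pi/2]$. The integral is then at most $2\eta n^{-2}+2\eta^2\le4\eta^2$. As $\|\delta(t)\|_2^2=d^{-1}\|\Delta(t)\|_{HS}^2$ and $\|\delta(t)\|_\infty\le\|\Delta(t)\|_{HS}$, we obtain (2) and (3).

Finally, the column $*$ of $\int\Delta(t)\,dt$ is $n^{-1}\beta_0\nu_*\,\nu(I-U)e_0$, and $\|(I-U)e_0\|^2=2\eta$. This gives (4).
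\end{proof}

We now multiply many free copies of these factors, letting $\eta$ decrease slowly along the product. Put
$$v=\sqrt{\log n}.$$

\begin{lemma}\label{product}
There are a weighted free group $\F$, integers $\ell_0$ and $K$ with $n\le K\le\ell_0\lesssim n^5$, and elements $x_k\in M_d[\F]$ for $|k|\le K$, with the following properties. Each $x_k$ is supported on simple words of weight $\ell_0+k$, and
$$X(t)=\sum_ke^{\ii kt}x_k\qquad\text{and}\qquad Y=\sum_kx_kx_k^*=\int X(t)X(t)^*dt$$
satisfy:
\begin{itemize}
\item[(1)] $E(X(t)^*X(t))=I$ for all $t$;
\item[(2)] $\|X(t)X(t)^*\|_2\lesssim1$ for $|t|\le\pi/4$;
\item[(3)] $\tau(Y^2)\gtrsim v$ and $\tau(Y^3)\lesssim v^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $m=n/\kappa=n^3d$. For $1\le l\le m$ put
$$\eta_l=\frac1{v\sqrt{1+l\kappa}}\in[1/n,1),\qquad\omega_l=\frac{\kappa\eta_l}{\sqrt{1+l\kappa}}.$$
Since $\sum_{l\le m}\kappa/(1+l\kappa)\asymp\log n=v^2$, we have
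\begin{equation}\label{sums}
\sum_{l=1}^m\kappa\eta_l^2\asymp1,\qquad\sum_{l=1}^m\omega_l\asymp v .
\end{equation}
By \eqref{phi} we also have
\begin{equation}\label{gauss}
\kappa\eta_l\int\phi^{l-1}\asymp\kappa\eta_l\int\phi^{2(l-1)}\asymp\omega_l .
\end{equation}

Let $u_l$ and $\delta_l$ be given by Lemma~\ref{factor} with $\eta=\eta_l$. Let $w_l$ be as in Lemma~\ref{twirl}, with letters of weight $1$. We use pairwise disjoint sets of letters for $u_1,w_1,\dots,u_m,w_m$. Define
$$X_0(t)=I,\qquad X_l(t)=X_{l-1}(t)\,u_l(t)\,w_l,\qquad X(t)=X_m(t).$$
The words that occur in $X(t)$ are concatenations of simple words in disjoint sets of letters. They are therefore simple, and their weights add. So $X(t)$ has the required form, with $\ell_0=m(n+5)$ and $K=mn$.

Put $y_l(t)=X_l(t)X_l(t)^*$ and $Y_l=\int y_l(t)\,dt$. Since $w_l$ is unitary,
\begin{equation}\label{increment}
y_l(t)-y_{l-1}(t)=X_{l-1}(t)\,\delta_l(t)\,X_{l-1}(t)^*.
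\end{equation}
In particular $Y_l$ does not involve the letters of $w_l$. Lemma~\ref{twirl} now shows that $E(X_l(t')^*X_l(t))$ and $E(X_l(t')^*Y_lX_l(t))$ are scalar matrices. By the last assertion of Lemma~\ref{free}, Lemma~\ref{factor}(1) and induction on $l$, we get
\begin{equation}\label{scalars}
\begin{aligned}
E\big(X_l(t')^*X_l(t)\big)&=\phi(t-t')^l\,I,\\
E\big(X_l(t')^*Y_lX_l(t)\big)&=\tau\big(X_l(t')^*Y_lX_l(t)\big)\,I .
\end{aligned}
\end{equation}
This contains (1).

In what follows, Lemma~\ref{free} is applied with $\F''$ generated by the letters of $u_l$ and $\F'$ generated by the earlier letters. It shows that the increment \eqref{increment} is orthogonal to $M_d[\F']$. Together with \eqref{scalars}, it also shows that this increment has $L^2$-norm $\|\delta_l(t)\|_2$. Thus for $|t|\le\pi/4$,
$$\|y_m(t)\|_2^2=1+\sum_l\|\delta_l(t)\|_2^2\lesssim1+\sum_l\kappa\eta_l^2\lesssim1 .$$
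This is (2).

To prove (3), put $D_l=Y_l-Y_{l-1}$. Then $\tau(Y_{l-1}D_l)=\tau(Y_{l-1}^2D_l)=0$. By Lemma~\ref{free} and \eqref{scalars},
$$\tau(D_l^2)=\iint\phi(t-t')^{2(l-1)}\,\tau\big(\delta_l(t)\delta_l(t')\big)\,dt\,dt'.$$
Lemma~\ref{factor}(2) and \eqref{gauss} give $\tau(D_l^2)\lesssim\omega_l$. For the reverse inequality, write $\phi(t)^{2(l-1)}=\sum_k\mu_ke^{\ii kt}$, where $\mu_k\ge0$. By Lemma~\ref{factor}(4) and \eqref{gauss},
$$\tau(D_l^2)=\sum_k\mu_k\Big\|\int e^{\ii kt}\delta_l(t)\,dt\Big\|_2^2\ge\mu_0\Big\|\int\delta_l(t)\,dt\Big\|_2^2\gtrsim\omega_l .$$
From \eqref{sums} we conclude that
\begin{equation}\label{second}
\tau(Y_l^2)\le\tau(Y^2)=1+\sum_{j=1}^m\tau(D_j^2)\asymp v\qquad(0\le l\le m).
\end{equation}

It remains to estimate the third moment. In the same way as above,
\begin{multline*}
\tau(Y_{l-1}D_l^2)=\iint\tau\big(X_{l-1}(t')^*Y_{l-1}X_{l-1}(t)\big)\\
\times\phi(t-t')^{l-1}\,\tau\big(\delta_l(t)\delta_l(t')\big)\,dt\,dt'.
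\end{multline*}
Since $Y_{l-1}\ge0$, the Cauchy--Schwarz inequality bounds the modulus of the first factor by
$$\tfrac12\tau\big(Y_{l-1}y_{l-1}(t)\big)+\tfrac12\tau\big(Y_{l-1}y_{l-1}(t')\big).$$
Integrating, and using Lemma~\ref{factor}(2), \eqref{gauss} and \eqref{second}, we obtain
$$\tau(Y_{l-1}D_l^2)\lesssim\omega_l\,\tau(Y_{l-1}^2)\lesssim\omega_lv .$$
The case $k=3$ of Lemma~\ref{free} gives
\begin{multline*}
\tau(D_l^3)=\iiint\big[\phi(t-t')\phi(t'-t'')\phi(t''-t)\big]^{l-1}\\
\times\tau\big(\delta_l(t)\delta_l(t')\delta_l(t'')\big)\,dt\,dt'\,dt''.
\end{multline*}
The trace in the integrand is $O(\kappa\eta_l)$ by Lemma~\ref{factor}(2), and $0\le\phi\le1$. Hence $|\tau(D_l^3)|\lesssim\omega_l$. Therefore
$$\tau(Y_l^3)-\tau(Y_{l-1}^3)=3\tau(Y_{l-1}D_l^2)+\tau(D_l^3)\lesssim\omega_lv .$$
Summing over $l$ gives $\tau(Y^3)\lesssim v^2$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{model}.}
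Keep the notation of Lemma~\ref{product}, and let $r=p/2\in(1,2]$. H\"older's inequality gives $\tau(Y^2)^{3-r}\le\tau(Y^r)\,\tau(Y^3)^{2-r}$. Hence $\tau(Y^r)\gtrsim v^{r-1}$, that is,
\begin{equation}\label{big}
\|Y\|_r^{1/2}\gtrsim v^{\frac12-\frac1p}.
\end{equation}

For a summable sequence $a$ on $\Z$ write $\tilde a(t)=\sum_ka(k)e^{-\ii kt}$, and put
$$x^a_j=\sum_ka(k-j)x_k=\int\tilde a(t)e^{-\ii jt}X(t)\,dt\qquad(j\in\Z).$$
By Parseval's identity,
\begin{equation}\label{parseval}
\begin{aligned}
\sum_jx_j^a(x_j^a)^*&=\int|\tilde a(t)|^2X(t)X(t)^*dt,\\
\sum_j(x_j^a)^*x_j^a&=\int|\tilde a(t)|^2X(t)^*X(t)\,dt .
\end{aligned}
\end{equation}
Fix once and for all a real even sequence $\chi$ with $\chi(0)=1$, such that $\tilde\chi$ is smooth, non-negative and supported in $[-\pi/4,\pi/4]$. Let $\chi_-(k)=\chi(k)$ for $k\le0$, and $\chi_-(k)=0$ for $k>0$. Then
\begin{equation}\label{half}
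\operatorname{Re}\tilde\chi_-(t)=\tfrac12\big(\tilde\chi(t)+1\big)\ge\tfrac12\qquad\text{for every }t .
\end{equation}
Write $f_j=x_j^\chi$ and $h_j=x_j^{\chi_-}$. Adjoin new letters $c_j$, $|j|\le2K$, of weight $2K+1-j$, and define
$$f=\sum_{|j|\le2K}f_jc_j,\qquad\rho=\ell_0+2K+\tfrac32 .$$
The words in $x_kc_j$ are simple and have weight $\rho-\frac12+k-j$. Consequently
$$T_\rho f=\sum_{|j|\le2K}h_jc_j .$$

\smallskip
\emph{The upper estimate.} In this paragraph all indices satisfy $|j|,|j'|\le2K$. The element $\sum_jf_jf_j^*$ and the elements $f_jc_jc_{j'}^{-1}f_{j'}^*$, $j\ne j'$, have pairwise disjoint supports. For $j\ne j'$, the word $gc_jc_{j'}^{-1}(g')^{-1}$ determines the words $g$ and $g'$ in the old letters. It follows that
\begin{align*}
\|f\|_4^4=\|ff^*\|_2^2&=\Big\|\sum_jf_jf_j^*\Big\|_2^2+\sum_{j\ne j'}\tr\big(E(f_j^*f_j)E(f_{j'}^*f_{j'})\big)\\
&\le\Big\|\sum_jf_jf_j^*\Big\|_2^2+\Big\|\sum_jE(f_j^*f_j)\Big\|_2^2 .
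\end{align*}
Both terms are bounded by an absolute constant. This follows from \eqref{parseval}, parts (1) and (2) of Lemma~\ref{product}, and the condition on the support of $\tilde\chi$.

\smallskip
\emph{The lower estimate.} Apply the conditional expectation onto the algebra of the old letters to $(T_\rho f)(T_\rho f)^*$. By \eqref{parseval} and \eqref{half}, we get
$$\|T_\rho f\|_p^2\ge\Big\|\sum_{|j|\le2K}h_jh_j^*\Big\|_r\ge\tfrac14\|Y\|_r-\|Z\|_r,\qquad Z=\sum_{|j|>2K}h_jh_j^*.$$
The $x_k$ are orthogonal and $\sum_k\|x_k\|_2^2=1$, so
$$\tau(Z)\le\sum_{|k|>K}\chi(k)^2\lesssim1/n .$$
Also $0\le Z\le\|\tilde\chi_-\|_\infty^2Y$, so that $\tau(Z^3)\lesssim v^2$. Hence
$$\|Z\|_r^2\le\tau(Z^2)\le\tau(Z)^{1/2}\tau(Z^3)^{1/2}\lesssim v/\sqrt n .$$
Since $\|Y\|_r\ge\tau(Y)=1$, we have $\|T_\rho f\|_p^2\ge\frac18\|Y\|_r$ for all large $n$. Now \eqref{big} completes the proof. \qed

\bigskip
Our next aim is to transfer this example to other groups. Let $\mu$ be a finitely supported symmetric probability measure on $G$, and let $(Z_k)$ be the random walk with step distribution $\mu$. By Kingman's theorem \cite{Ki}, $|Z_k|/k$ converges almost surely to a constant $\sigma\ge0$, called the \emph{speed} of $\mu$.

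The speed is positive whenever the support of $\mu$ generates a non-amenable subgroup. Indeed, Kesten's theorem \cite{Ke} then gives $\sup_g\mu^{*k}(g)\le\varrho^k$ for some $\varrho<1$, while the balls of $G$ grow at most exponentially.

\begin{theorem}\label{matrix}
Let $G$ be a finitely generated group that carries a finitely supported symmetric probability measure of positive speed, for instance any finitely generated non-amenable group. Then for every word length and every $1<p<\infty$ with $p\ne2$,
$$\sup_N\|S_N\|_{p,\cb}=\infty .$$
\end{theorem}

In the next two lemmas, $\F$, $f$ and $\rho$ are those of Theorem~\ref{model}, and $2<p\le4$. The first is a finite-dimensional form of Fell's absorption principle.

\begin{lemma}\label{fell}
For every $\varepsilon>0$ there are $d'$ and matrices $A_g\in M_{d'}$, $g\in\supp f$, such that for every group $G$ and every homomorphism $\pi:\F\to G$,
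$$\Big\|\sum_gA_g\otimes\pi(g)\Big\|_p\le\|f\|_p+\varepsilon,\qquad
\Big\|\sum_{\ell(g)\le\rho}A_g\otimes\pi(g)\Big\|_p\ge\|T_\rho f\|_p-\varepsilon .$$
\end{lemma}

\begin{proof}
Let $\Sigma$ be the union of the finite sets given by Lemma~\ref{moments} for $f$ and for $T_\rho f$. Since $\F$ is residually finite, there is a homomorphism $q$ onto a finite group $\Gamma$ that kills no non-trivial word in the support of an element of $\Sigma$. Let $\lambda_\Gamma$ be the regular representation of $\Gamma$. The $*$-homomorphism
$$\Pi z=\sum_g\hat z(g)\otimes\lambda_\Gamma(q(g))\otimes\pi(g)$$
preserves the trace of each element of $\Sigma$, whatever $\pi$ is. Take $A_g=\hat f(g)\otimes\lambda_\Gamma(q(g))$.
\end{proof}

\begin{lemma}\label{walk}
Let $\mu$ be a finitely supported symmetric probability measure on $G$ with speed $\sigma$, and let $H$ be the subgroup generated by its support. There are homomorphisms $\pi_k:\F\to H$ such that
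$$|\pi_k(g)|=k\sigma\ell(g)+o(k)\qquad\text{for all }g\in\supp f .$$
\end{lemma}

\begin{proof}
Choose the images of the letters independently at random, the image of a letter $a$ having distribution $\mu^{*\lfloor k\ell(a)\rfloor}$. Let $g$ be a simple word. Since $\mu$ is symmetric and no letter is repeated, $\pi_k(g)$ has distribution $\mu^{*k'}$ with $k'=k\ell(g)+O(1)$. Hence $|\pi_k(g)|/k\to\sigma\ell(g)$ in probability. As $\supp f$ is finite, we can choose suitable realizations.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{matrix}.}
We may assume that $2<p\le4$. Take $\pi_k$ from Lemma~\ref{walk}, with $\sigma>0$, and let $N=\lfloor k\sigma\rho\rfloor$. The weights of the words in $\supp f$ differ from $\rho$ by at least $1/2$. So for large $k$ and all $g\in\supp f$,
$$|\pi_k(g)|\le N\quad\Longleftrightarrow\quad\ell(g)\le\rho .$$
Thus $S_N$ maps the first sum in Lemma~\ref{fell} to the second. Letting $\varepsilon\to0$, we obtain
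$$\sup_N\|S_N\|_{p,\cb}\ge\|T_\rho f\|_p/\|f\|_p .$$
Since $\|f\|_p\le\|f\|_4$, the right side tends to infinity with $n$. \qed

\medskip
For the usual length on a free group we get a rate.

\begin{corollary}
On a non-abelian free group with its free generators, for $4/3\le p\le4$ and all large $N$,
$$\|S_N\|_{p,\cb}\gtrsim(\log N)^{\frac12\left|\frac12-\frac1p\right|}.$$
\end{corollary}

\begin{proof}
By duality we may assume that $2<p\le4$. Let $a$ and $b$ be two of the free generators. Apply Theorem~\ref{model} with $n\asymp N^{1/5}$, chosen so that $2\rho\le N$. In the words of $\supp f$, the letters of type $s_j$ occur in runs of constant sign, and all other letters occur with exponent $+1$. Let $\pi$ send each letter of type $s_j$ to $a$, and each other letter $c$ to $b^{2\ell(c)}$. There is no cancellation, and so
$$|\pi(g)b^{N-2\rho}|=N+2(\ell(g)-\rho)\qquad(g\in\supp f).$$
It remains to multiply the sums in Lemma~\ref{fell} on the right by the unitary $b^{N-2\rho}$.
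\end{proof}

We now remove the matrix coefficients, by realizing them inside $\LL(G)$ with words that are comparatively short.

\begin{theorem}\label{scalar}
Let $G$ be a non-elementary hyperbolic group, for instance a non-abelian free group of finite rank, or a finitely generated group containing $\F_2\times\F_2$. Then for every word length and every $1<p<\infty$ with $p\ne2$,
$$\sup_N\|S_N\|_p=\infty .$$
In particular, there is $x\in L^p(\LL(G))$ with $\sup_N\|S_Nx\|_p=\infty$.
\end{theorem}

The second case includes $\mathrm{SL}_k(\Z)$ for $k\ge4$. For the first case we use the following standard facts about a hyperbolic group $G$ (see \cite[Chapter 8]{GH}). If $G$ is non-elementary, it contains free subgroups of every finite rank. The powers of an element $h$ of infinite order form a quasi-geodesic, so that $\sigma(h)=\lim_j|h^j|/j>0$. If two elements of infinite order have no common non-trivial power, their fixed points on the boundary are disjoint.

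\begin{lemma}\label{hyperbolic}
Let $G$ be hyperbolic and let $H\le G$ be a free subgroup. Let $h_1,\dots,h_m$ belong to a basis of $H$, with $h_i\ne h_{i+1}$, and let $z_0,\dots,z_m\in H$. Then, as all the $|j_i|$ tend to infinity,
$$|z_0h_1^{j_1}z_1\cdots h_m^{j_m}z_m|=(1+o(1))\sum_i|j_i|\,\sigma(h_i).$$
\end{lemma}

\begin{proof}
The word equals $g_1^{j_1}\cdots g_m^{j_m}z$, where $z$ is fixed and $g_i$ is a fixed conjugate of $h_i$ by an element of $H$. In particular $\sigma(g_i)=\sigma(h_i)$. Passing to the abelianization of $H$, we see that $g_i$ and $g_{i+1}$ have no common non-trivial power. So their fixed points are disjoint, and the Gromov products $(g_i^{j}\,|\,g_{i+1}^{j'})_e$ are bounded by a constant $C$, uniformly in $j,j'\in\Z$.

Put $x_0=e$ and $x_i=g_1^{j_1}\cdots g_i^{j_i}$, so that $(x_{i-1}|x_{i+1})_{x_i}\le C$. Let $\delta$ be the constant in the four-point condition, and suppose that every $|g_i^{j_i}|$ exceeds $2C+2\delta$. We claim that $(x_0|x_{i+1})_{x_i}\le C+\delta$ for $1\le i<m$. This is clear for $i=1$. If it holds for $i-1$, then
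$$(x_0|x_{i-1})_{x_i}=|g_i^{j_i}|-(x_0|x_i)_{x_{i-1}}>C+\delta .$$
The inequality
$$C\ge\min\{(x_{i-1}|x_0)_{x_i},(x_0|x_{i+1})_{x_i}\}-\delta$$
then gives the claim for $i$. Hence $|x_m|=\sum_i|g_i^{j_i}|+O(1)$, and the lemma follows.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{scalar}.}
The last assertion follows from the first by the uniform boundedness principle. Let $2<p\le4$, and take $\F$, $d$, $f$ and $\rho$ from Theorem~\ref{model}. It suffices to prove that
\begin{equation}\label{goal}
\sup_N\|S_N\|_p\ge\|T_\rho f\|_p/\|f\|_p .
\end{equation}

\smallskip
\emph{The hyperbolic case.} Choose a free subgroup $H\le G$ with a basis $(h_a)$ indexed by the letters $a$ of $\F$. Then $\LL(H)$ is a $\mathrm{II}_1$ factor. Choose a unital system of $d\times d$ matrix units $(e_{ij})$ in it. For each letter $a$, choose a spectral projection $q_a$ of the Haar unitary $h_a$ with trace $1/d$. Choose also a partial isometry $v_a\in\LL(H)$ with $v_a^*v_a=q_a$ and $v_av_a^*=e_{11}$.

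For $k\in\mathbb N$ put $k_a=\lfloor k\ell(a)/\sigma(h_a)\rfloor$. Since $q_a$ commutes with $h_a$, the element
$$\sum_{i=1}^de_{i1}\,v_ah_a^{k_a}v_a^*\,e_{1i}$$
is a unitary, and it commutes with the matrix units. Sending each letter $a$ to this unitary, and the matrix units of $M_d$ to the $e_{ij}$, defines a unital $*$-homomorphism $\Pi_k:M_d[\F]\to\LL(H)$.

Let $g=a_1^{j_1}\cdots a_m^{j_m}\ne e$, with $a_i\ne a_{i+1}$ and $j_i\ne0$. Then
$$\Pi_k(e_{ij}\otimes g)=z_0\,h_{a_1}^{j_1k_{a_1}}z_1\cdots h_{a_m}^{j_mk_{a_m}}z_m,$$
where $z_0,\dots,z_m\in\LL(H)$ are contractions independent of $k$. By Kaplansky's density theorem, each $z_i$ can be approximated in $L^2$ by finitely supported contractions $z_i'$. Replacing the $z_i$ by the $z_i'$ changes the product by at most $\sum_i\|z_i-z_i'\|_2$ in $L^2$, uniformly in $k$. By Lemma~\ref{hyperbolic}, the new product is supported on elements of length $k\ell(g)+o(k)$.

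This has two consequences. First, $\tau(\Pi_k(e_{ij}\otimes g))\to0$ for every $g\ne e$. Thus $\tau\circ\Pi_k\to\tau$ pointwise, and Lemma~\ref{moments} gives
$$\|\Pi_kz\|_s\to\|z\|_s\qquad(z\in M_d[\F],\ 1\le s<\infty).$$
Second, let $N_k=\lfloor k\rho\rfloor$. No word of $\supp f$ has weight $\rho$, and $S_{N_k}$ is a contraction on $L^2$. Therefore
$$\|S_{N_k}\Pi_kf-\Pi_kT_\rho f\|_2\to0 .$$
For $z\in M_d[\F]$ and $1/p+1/p'=1$, we deduce that
$$|\tau(z\,T_\rho f)|=\lim_k|\tau(\Pi_kz\cdot S_{N_k}\Pi_kf)|\le\|z\|_{p'}\,\|f\|_p\,\sup_N\|S_N\|_p .$$
Since $M_d[\F]$ is dense in $L^{p'}$, this proves \eqref{goal}.

\smallskip
\emph{The case of a product.} Let $H_1\times H_2\le G$ with $H_1\cong H_2\cong\F_2$. Fix $\varepsilon>0$, and take the matrices $A_g$ of Lemma~\ref{fell}. Embed $M_{d'}$ unitally in the factor $\LL(H_2)$. For any homomorphism $\pi:\F\to H_1$, the two sums in that lemma then become elements of $\LL(H_1\times H_2)$ with the same $L^p$-norms. Choose finitely supported $A_g'\in\LL(H_2)$ with $\sum_g\|A_g-A'_g\|_p\le\varepsilon$.

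Now apply Lemma~\ref{walk} to the simple random walk on $H_1$, whose speed $\sigma$ in the metric of $G$ is positive. The element $A_g'\pi_k(g)$ is supported on words of length $k\sigma\ell(g)+o(k)$. So for large $k$ and $N=\lfloor k\sigma\rho\rfloor$,
$$S_N\Big(\sum_gA_g'\pi_k(g)\Big)=\sum_{\ell(g)\le\rho}A_g'\pi_k(g).$$
Hence $\|S_N\|_p\ge(\|T_\rho f\|_p-2\varepsilon)/(\|f\|_p+2\varepsilon)$, and \eqref{goal} follows. \qed

\begin{corollary}
Let $G$ be a hyperbolic group with a word length, and let $1<p<\infty$, $p\ne2$. Then $S_Nx\to x$ for every $x\in L^p(\LL(G))$ if and only if $G$ is virtually cyclic.
\end{corollary}

\begin{proof}
Necessity follows from Theorem~\ref{scalar}, and the case of a finite group is trivial. Suppose that an infinite cyclic subgroup $\langle h\rangle$ has finite index in $G$. By the stability of quasi-geodesics, $|h^{i+j}|=|h^i|+|h^j|+O(1)$ for $i,j\ge0$. Hence $|h^j|=\sigma(h)|j|+O(1)$. So the ball of radius $N$ meets each coset $\langle h\rangle g$ in a set that differs from $\{h^jg:|j|\le N/\sigma(h)\}$ by a bounded number of points. The projection onto a coset is a contraction on $L^p$. By the theorem of M.~Riesz, the $S_N$ are therefore uniformly bounded, and convergence follows by density.
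\end{proof}

\begin{remarks}
(1) Theorem~\ref{scalar} implies that, for these groups and $p\ne2$, no enumeration of $G$ by non-decreasing word length is a Schauder basis of $L^p(\LL(G))$.

(2) The function $1-\Theta$ in Lemma~\ref{blaschke} has size about $1$ on an arc of length $\eta$, and size about $\eta$ on a fixed arc away from that one. This is the familiar profile behind Kolmogorov's weak type inequality. With a fixed value of $\eta$, the second sum in \eqref{sums} would be comparable to the square root of the first. The gain comes from using $\log n$ different scales of $\eta$ in the same product.
\end{remarks}

We close with two questions that our method leaves open.

\smallskip
\noindent{\bf Problems.} (1) Does $\sup_N\|S_N\|_p=\infty$ hold, without matrix coefficients, for every finitely generated non-amenable group and every $p\ne2$?

(2) Is there an enumeration of $\F_2$, unrelated to the word length, that is a Schauder basis of $L^p(\LL(\F_2))$ for some $p\ne2$?

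\end{document}
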